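\documentclass[twocolumn,prl,floatfix]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{Exact limits on the pressure and density of cavitated glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using only force balance and a local yield condition, we determine all
pressures $P$ at which a glass with void fraction $f$ can remain at
rest. The void space is arbitrary, ranging from one cavity to a
percolating network, and the yield stress may depend on pressure. For a
constant yield stress $Y$, the condition $|P|\le\frac23 Y\ln(1/f)$ is
necessary and sufficient for such a state to exist. This replaces the
best known general bound, which grows as $f^{-1/2}$, and proves the
conjecture that an assemblage of hollow spheres is the strongest porous
solid under hydrostatic load. Combined with an equation of state, the
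result gives a window of forbidden pressures, which forces cavitation to
be abrupt. It also gives sharp limits on the pressure jump, the
co-existence density, the hysteresis loop and the excess pressure left
by an expansion-compression cycle. Extensions to creep and to
superposed shear are derived.
\end{abstract}

\maketitle

\section{Introduction}

Amorphous solids under tension often fail through the opening of
cavities \cite{bouchaud,murali,guan}, a process that can be viewed as a
separation into a gas and a glass \cite{sastry,testard}. Chaudhuri and
Horbach \cite{ch} followed it in simulations of a slowly expanded
Lennard-Jones glass. They found that the pressure jumps when the first
cavity opens and that the surrounding glass densifies. The system then
stays at negative pressure for very long times, whether the voids are
spherical or form a network. Recompression follows a different isotherm
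and ends above the initial pressure.

Later simulations have shown that the jump sharpens with system size
\cite{altabet,dattani1}, that it starts from a mechanical instability
\cite{shimada,dattani1}, and that shear promotes it \cite{dattani2}.
Recently, the response before the jump was found to be mostly elastic,
though strongly nonlinear \cite{kaur}. These studies sample particular
models along particular paths. They leave open which cavitated states
can exist at all, and how large the jump has to be.

Continuum plasticity answers such questions when the geometry is
prescribed. Spherical cavities are well understood
\cite{hill,carroll,huang,thore}. A hollow sphere with yield stress $Y$
and void fraction $f$ supports a pressure of magnitude
$\frac23Y\ln(1/f)$, which is the basis of Gurson's criterion
\cite{gurson} and of its extension to creep \cite{lps}. A cavitating
glass, however, selects its own geometry. For arbitrary geometries, the
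best result known to us is the variational bound of Ponte Casta\~neda
and Suquet \cite{ponte,suquet},
\begin{equation}
|P|\le \tfrac23 Y\,(1-f)/\sqrt f .
\label{old}
\end{equation}
At small $f$, it exceeds the hollow-sphere value by an unbounded factor.
Idiart \cite{idiart} showed that certain laminates reproduce the
hollow-sphere value. On this evidence, he put forward the conjecture
that the hydrostatic results of Refs.~\cite{gurson,lps} are upper bounds
for every macroscopically isotropic distribution of voids. We are not
aware of an earlier proof.

The goal of our work is to find the complete set of arrested states
without prescribing the geometry. We prove the conjecture for all
periodic void spaces, isotropic or not, and extend it to the
pressure-dependent yield stresses that are relevant for glasses. We then
derive quantitative, geometry-independent counterparts of the
observations of Ref.~\cite{ch}. The work is analytical throughout.

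Our tools come from analysis. Ouyang, Spector and Stockdale \cite{oss}
used an obstacle problem to localise a mean-square identity, and we
borrow this device. Our test functions are of Burkholder's type
\cite{burkholder}. In two dimensions, our inequality (\ref{key}) reduces
to a theorem of \v{S}ver\'ak \cite{sverak}, and related planar
inequalities are proved in Refs.~\cite{eh,aips,guerra,agazzi}. The
auxiliary estimate (\ref{major}) is closely related to the extension of
\v{S}ver\'ak's theorem to Hessians in higher dimensions \cite{fz}. What
we add is the inequality for three-dimensional stress fields and the
resulting solution of the porous-solid problem. All proofs are given
below.

\section{Setup and protocol}

We consider a periodic cubic box of any size and denote volume averages
by $\av{\cdot}$. The void space is any measurable set, with indicator
function $\chi$ and volume fraction $f=\av{\chi}$. The density and
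pressure of the gas are neglected. The stress $\sigma$ is a symmetric,
square-integrable, periodic field with
\begin{equation}
\nabla\cdot\sigma=0,\qquad \chi\,\sigma=0 .
\label{balance}
\end{equation}
The first equation holds in the weak sense in the whole box, so it
includes the boundary conditions at the cavity walls. We define
\begin{equation}
m=\tfrac13\,\mathrm{tr}\,\sigma,\quad
s=\sqrt{\tfrac23}\,(\sigma-mI),\quad z=|s| ,
\end{equation}
with $|s|^2=s:s$. Thus, $m$ is the local tension and $\frac32z$ is the
von Mises stress. The bulk tension is $\tau=\av{m}=-P$.

We call a state {\it arrested} if it obeys Eq.~(\ref{balance}) and the
yield condition
\begin{equation}
z\le g(m) .
\label{yield}
\end{equation}
Here, $g$ is concave and continuously differentiable, with $g(0)>0$ and
$\sup|g'|<1$. Arbitrary residual stresses are allowed. The main example
is the Drucker-Prager form
\begin{equation}
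g(m)=k-\mu m,\qquad k=\tfrac23Y,\quad 0\le\mu<1 ,
\label{dp}
\end{equation}
which is the von Mises condition for $\mu=0$. The positive zero $t_s$ of
$g$ is the largest tension that the uniform glass can bear. If there is
no such zero, we set $t_s=\infty$. A slow expansion or compression is a
sequence of arrested states, with no restriction on how voids open,
merge or close between steps.

Equation (\ref{balance}) also holds exactly for particles. For pair
potentials $V_{ij}$ and a smooth normalised weight $w$ of range $\ell$,
the coarse-grained stress is \cite{hardy}
\begin{equation}
\sigma=\sum_{i<j}V_{ij}'\,
\frac{{\bf r}_{ij}\otimes{\bf r}_{ij}}{r_{ij}}
\int_0^1\! w({\bf r}-{\bf r}_i-\lambda{\bf r}_{ij})\,d\lambda ,
\label{hardy}
\end{equation}
with ${\bf r}_{ij}={\bf r}_j-{\bf r}_i$. Its average is the virial
stress. Its divergence is $\sum_i{\bf F}_i\,w({\bf r}-{\bf r}_i)$, with
${\bf F}_i$ the force on particle $i$, and so vanishes in any inherent
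structure. Moreover, $\sigma=0$ at distances greater than $R_c/2+\ell$
from all particles, where $R_c$ is the largest cutoff. With this
definition of the voids, the bound (\ref{main}) below applies to every
inherent structure of the model of Ref.~\cite{ch}. One may use any $g$
of the above class that encloses the local stresses, surface stresses
included.

Finally, for a periodic function $u$ with square-integrable second
derivatives, we write
$B[u]=\sqrt{3/2}\,(\nabla\nabla u-\frac13I\nabla^2u)$. Parseval's
identity, and force balance tested with $\nabla u$, give
\begin{align}
\av{|B[u]|^2}&=\av{(\nabla^2u)^2}, \label{iso}\\
\av{m\nabla^2u}&=-\av{s:B[u]} . \label{work}
\end{align}
We use $y_\pm=\max(\pm y,0)$. Pointwise statements hold almost
everywhere.

\section{Results}

\subsection{Pressure of arrested states}

To state the main result, we define $Z(t)$ as the unique solution of
$Z=g(t+Z)$, and set
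\begin{equation}
F(t)=\exp\left[-\int_0^t\frac{dt'}{Z(t')}\right],\qquad 0\le t<t_s ,
\label{F}
\end{equation}
with $F=0$ for $t\ge t_s$. The functions $\tilde Z$ and $\tilde F$ are
obtained in the same way from $g(-m)$.

{\it For $0<f<1$, an arrested state with void fraction $f$ and pressure
$P$ exists if and only if}
\begin{equation}
f\le
\begin{cases}
F(-P), & P\le0,\\
\tilde F(P), & P\ge0 .
\end{cases}
\label{main}
\end{equation}

For the form (\ref{dp}), one has $Z=(k-\mu t)/(1+\mu)$ and
$\tilde Z=(k+\mu t)/(1-\mu)$. The allowed pressures are then
\begin{equation}
-\frac k\mu\left(1-f^{\frac{\mu}{1+\mu}}\right)\le P\le
\frac k\mu\left(f^{-\frac{\mu}{1-\mu}}-1\right),
\label{dpwindow}
\end{equation}
and for $\mu=0$,
\begin{equation}
|P|\le k\ln(1/f).
\label{log}
\end{equation}
At $f=0.01$, for example, Eq.~(\ref{log}) lowers the bound (\ref{old})
from $9.9k$ to $4.6k$, and no further improvement is possible.

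The substitution $\sigma\to-\sigma$ exchanges the two cases of
Eq.~(\ref{main}), and $P=0$ is realised by $\sigma=0$. We may therefore
assume $\tau>0$. The derivation has five steps.

{\it (i) An obstacle problem.} Let $y$ be square integrable, with
$\av{y}<0$. We claim that there are a periodic function $u$ with
square-integrable second derivatives and a set $\Omega$, with indicator
$\chi_\Omega$, such that
\begin{equation}
\begin{gathered}
-\nabla^2u=y\,\chi_\Omega ,\\
\nabla\nabla u=0\ \text{ and }\ y\le0\ \text{ outside }\Omega .
\end{gathered}
\label{obst}
\end{equation}
This is a periodic version of a classical construction \cite{ks}. If
$y_+=0$, we take $u=0$ and $\Omega$ empty. Otherwise,
$0<\av{y_+}<\av{y_-}$, and we minimise the continuous convex functional
\[
J[u]=\av{\tfrac12|\nabla u|^2-y_+u+y_-u_+}
\]
over the periodic Sobolev space $H^1$. For $u=c+u_0$ with $\av{u_0}=0$,
\[
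J\ge\av{\tfrac12|\nabla u_0|^2-|y||u_0|}+\av{y_-}c_+-\av{y_+}c .
\]
By Poincar\'e's inequality, $J$ is coercive, so a minimiser exists. It
satisfies
\[
-\nabla^2u=y_+-\eta\,y_- ,
\]
where $0\le\eta\le1$, with $\eta=1$ where $u>0$ and $\eta=0$ where
$u<0$. The right side is square integrable, and hence so is
$\nabla\nabla u$.

Multiplying by $u_-$ and averaging, we get
$-\av{|\nabla u_-|^2}=\av{y_+u_-}\ge0$. Thus $u_-$ is a constant, and
this constant is zero because $\av{y_+}>0$. We set $\Omega=\{u>0\}$. The
gradient of a Sobolev function vanishes almost everywhere on each of its
level sets. Applying this twice gives $\nabla\nabla u=0$ on $\{u=0\}$.
There, $y_+=\eta y_-$, which forces $y_+=0$. This proves
Eq.~(\ref{obst}).

{\it (ii) An inequality for balanced stresses.} For real $a$, let
\[
U_a=(a-m+z)_+\,(a-m-z).
\]
We show that force balance alone implies
\begin{equation}
\av{(m-\tau)^2-z^2}\le0,\qquad \av{U_a}\le0\ \ (a\le\tau).
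\label{key}
\end{equation}
The first inequality is known and goes back to Tartar \cite{cmo}. To
obtain it, we solve $\nabla^2u=m-\tau$. Equations (\ref{work}) and
(\ref{iso}) and the Cauchy-Schwarz inequality then give
$\av{(m-\tau)^2}\le\av{z^2}^{1/2}\av{(m-\tau)^2}^{1/2}$.

For the second inequality, we put $y=a-m$. Then $U_a\le y^2-z^2$
everywhere: the two sides agree if $y+z>0$, and otherwise
$U_a=0\le y^2-z^2$. This settles the case $a=\tau$. For $a<\tau$, we
have $\av{y}<0$ and take $u$ and $\Omega$ from step (i). Since
$\av{\nabla^2u}=0$ and $B[u]$ vanishes outside $\Omega$,
\begin{align*}
\av{y^2\chi_\Omega}&=\av{m\nabla^2u}=-\av{\chi_\Omega\,s:B[u]}\\
&\le\av{z^2\chi_\Omega}^{1/2}\av{y^2\chi_\Omega}^{1/2}.
\end{align*}
Hence $\av{U_a\chi_\Omega}\le\av{(y^2-z^2)\chi_\Omega}\le0$. Outside
$\Omega$, we have $y\le0$ and therefore $U_a\le0$. This proves
Eq.~(\ref{key}).

{\it (iii) Superposition.} The derivative $Z'=g'/(1-g')$ is bounded,
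non-increasing and larger than $-\frac12$. Further, $Z(0)>0$, and $Z$
has the same zeros as $g$. The integral in Eq.~(\ref{F}) thus diverges
at $t_s$, and $F$ falls continuously from $1$ to $0$. On $[0,t_s)$,
\begin{equation}
F''=(1+Z')\frac{F}{Z^2},\quad
\left(\frac F{Z^2}\right)'=-(1+2Z')\frac F{Z^3},
\label{Fpp}
\end{equation}
so $F''$ is positive and decreasing.

Condition (\ref{yield}) requires $m\le t_s$, and $m=0$ in the voids, so
$\tau<t_s$. Let $\phi$ equal $F$ on $[0,\tau]$, continued beyond each end
point by its second-order Taylor polynomial there. With the positive
measure $d\nu=-dF''$, we have for all real $\alpha$
\begin{align*}
\phi(\alpha)={}&F(\tau)+F'(\tau)(\alpha-\tau)
+\tfrac12F''(\tau)(\alpha-\tau)^2\\
&+\tfrac12\int_0^\tau(a-\alpha)_+^2\,d\nu(a),
\end{align*}
as is seen by differentiating twice. We now set
\[
\alpha=m-z,\qquad \Phi=\phi(\alpha)+z\,\phi'(\alpha).
\]
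Term by term, this gives
\begin{align*}
\Phi={}&F(\tau)+F'(\tau)(m-\tau)\\
&+\tfrac12F''(\tau)\left[(m-\tau)^2-z^2\right]
+\tfrac12\int_0^\tau U_a\,d\nu(a).
\end{align*}
The second term averages to zero, and Eq.~(\ref{key}) controls the last
two. Therefore,
\begin{equation}
\av{\Phi}\le F(\tau).
\label{Phi}
\end{equation}

{\it (iv) Use of the yield condition.} In the voids, $\alpha=z=0$ and
$\Phi=1$. We show that $\Phi\ge0$ in the glass. The function
$\zeta-g(\alpha+\zeta)$ increases with $\zeta$ and vanishes at
$\zeta=Z(\alpha)$, so Eq.~(\ref{yield}) is equivalent to
$z\le Z(\alpha)$. For $0\le\alpha\le\tau$, it follows that
$\Phi=F(\alpha)[1-z/Z(\alpha)]\ge0$.

For other $\alpha$, let $t_0$ be the nearer end point of $[0,\tau]$, and
put $\xi=(\alpha-t_0)/Z(t_0)$ and $\omega=1+Z'(t_0)>\frac12$. Then
\[
\frac{\Phi}{F(t_0)}=1-\xi+\frac\omega2\xi^2
+\frac{z}{Z(t_0)}(\omega\xi-1).
\]
Since $Z$ is concave, $0\le z/Z(t_0)\le1+(\omega-1)\xi$. At $z=0$, the
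right side is positive, its discriminant being $1-2\omega<0$. At the
upper limit, it equals $\omega(\omega-\frac12)\xi^2\ge0$. Being linear
in $z$, it is non-negative in between. Thus $\Phi\ge\chi$, and
Eq.~(\ref{Phi}) gives $f\le F(\tau)$.

{\it (v) Attainment.} Here, we use the classical hollow sphere and
Hashin's assemblage \cite{hashin}. In a ball of radius $R$, we place a
concentric cavity of radius $f^{1/3}R$. In the shell, we define $t(r)$
by $F(t)=fR^3/r^3$ and choose the radial and tangential stresses
\[
\sigma_{rr}=t,\qquad \sigma_\perp=t+\tfrac32Z(t).
\]
Then $dt/dr=3Z/r=2(\sigma_\perp-\sigma_{rr})/r$, which is force balance,
and $t=0$ at the cavity wall. Also, $m=t+Z$ and $z=Z=g(m)$. The outer
surface carries the normal traction $\tau=F^{-1}(f)$.

It follows that $\sigma-\tau I$, extended by zero outside the ball, is
divergence free and has zero integral. By Vitali's covering theorem,
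disjoint balls can fill the box up to a set of zero volume. The fields
are uniformly bounded, so together they form an arrested state with
$f=F(\tau)$. Multiplying $\sigma$ by a factor in $[0,1]$ preserves
Eq.~(\ref{yield}) and gives every smaller tension. This completes the
proof of Eq.~(\ref{main}).

\subsection{Onset of cavitation}

To pass from the void fraction to the overall density $\rho$, we need
information on the local density $\varrho$ of the glass. We take $t_s$
finite and assume that
\begin{equation}
\varrho\ge\rho_*(1-m/K),\qquad K>t_s ,
\label{eos}
\end{equation}
with constants $\rho_*$ and $K$. We speak of a {\it linear glass} if
equality holds. Elastic softening \cite{kaur} is covered by the
inequality. Indeed, if $d\varrho/dm\le-c<0$ over the relevant stresses,
one can use the line of slope $-c$ through the end point
$(t_s,\varrho(t_s))$ of the uniform branch.

Let $\delta=1-\rho/\rho_*$ be the dilation. Averaging Eq.~(\ref{eos})
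over the glass gives $\delta\le f+\tau/K$. By Eq.~(\ref{main}), every
arrested state under tension therefore satisfies
\begin{equation}
\delta\le h(\tau)\equiv F(\tau)+\tau/K .
\label{h}
\end{equation}
The function $h$ is strictly convex, with $h(0)=1$ and
$h(t_s)=t_s/K\equiv\delta_s<1$. By Eq.~(\ref{Fpp}), $F/Z^2$ is bounded,
so $F'=-F/Z\to0$ and $h'\to1/K>0$ at $t_s$. Hence $h$ has an interior
minimum, of value $\delta_c<\delta_s$.

For $\delta_c<\delta\le\delta_s$, the equation $h=\delta$ has two roots
$\tau_1<\tau_2$, and {\it no arrested state has a tension between them}.
The states split into two families,
\begin{equation}
\begin{aligned}
\tau\ge\tau_2,&\quad f\le F(\tau_2) &&\text{(stretched)},\\
\tau\le\tau_1,&\quad f\ge F(\tau_1) &&\text{(cavitated)},
\end{aligned}
\label{gap}
\end{equation}
where the last inequality follows from $f\ge\delta-\tau_1/K$. For
$\delta>\delta_s$, only the cavitated family remains.

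A glass that is still in the stretched family at some $\delta>\delta_c$
must thus leave it on further expansion, at $\delta_s$ at the latest. It
can do so only by a pressure jump of at least $\tau_2-\tau_1$. No choice
of the number, shape or arrangement of the cavities can smooth out this
jump, and its minimum size does not depend on the size of the system.
For a linear glass, both edges of the gap are attained, by step (v) or,
if $\tau_2=t_s$, by the uniform state.

For the form (\ref{dp}) with $\mu>0$, we have $t_s=k/\mu$ and
$h=\delta_s(1-x)+x^{1+1/\mu}$, where $x=1-\tau/t_s$. This gives
\begin{equation}
\delta_c=\delta_s\left[1-\frac1{1+\mu}
\left(\frac{\mu\,\delta_s}{1+\mu}\right)^{\mu}\right].
\end{equation}
At $\delta=\delta_s$, the roots are $x=0$ and $x=\delta_s^\mu$. When the
uniform glass cavitates at the end of its branch, the pressure jump and
the void fraction therefore obey
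\begin{equation}
\Delta P\ge t_s\,\delta_s^{\,\mu},\qquad f\ge\delta_s^{\,1+\mu}.
\label{jump}
\end{equation}
For the illustrative values $\delta_s=0.1$ and $\mu=0.2$, at least
$63\%$ of the tension is lost, and at least $6.3\%$ of the volume turns
into void.

\subsection{Density of the surrounding glass}

The mean density of the glass phase is $\rho_{\rm g}=\rho/(1-f)$.
Equation (\ref{main}) thus links the three quantities measured after
cavitation in Ref.~\cite{ch},
\begin{equation}
1-\rho/\rho_{\rm g}\le F(-P),
\end{equation}
and this relation needs no equation of state. The sudden densification
reported there has its counterpart in Eq.~(\ref{jump}), which gives
$\rho_{\rm g}\ge\rho/(1-\delta_s^{1+\mu})$.

For a linear glass, we have exactly
\begin{equation}
\rho_{\rm g}=\rho_*\left[1+\frac{P}{K(1-f)}\right].
\label{rhog}
\end{equation}
At given $f$, the possible co-existence densities fill the interval
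obtained by letting $P$ run through the range (\ref{main}). As $f\to1$,
this range behaves as $-Z(0)\le P/(1-f)\le\tilde Z(0)$. The pressure
therefore vanishes at low densities, but the interval for
$\rho_{\rm g}$ retains the width $\rho_*[Z(0)+\tilde Z(0)]/K$. For
arrested states, the binodal is thus a band. Estimates from quenches
\cite{testard} and from expansion \cite{ch} need not coincide.

\subsection{Exploring creep and shear}

In order to treat finite expansion rates and non-hydrostatic loads, we
derive an estimate that involves only the geometry. For $0<f<1$, let
$\nabla^2\psi=\chi/f-1$ and $b=B[\psi]$. Since $m\chi=0$,
Eq.~(\ref{work}) gives
\begin{equation}
\tau=\av{s:b}.
\label{taub}
\end{equation}
We claim that
\begin{equation}
\av{(1-\chi)\,G(|b|^2)}\le\int_f^1G(v^{-2})\,dv
\label{major}
\end{equation}
for every continuous, non-decreasing, concave $G$ on $[0,\infty)$.

To see this, we fix $v\in(f,1)$ and apply step (i) to $y=\chi-f/v$. As
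$y>0$ in the voids, they lie in $\Omega$. Hence
$\nabla^2(\psi+u/f)=\chi_\Omega/v-1$, and averaging shows that
$\av{\chi_\Omega}=v$. Outside $\Omega$, we have $B[\psi+u/f]=b$, so
Eq.~(\ref{iso}) yields $\av{(1-\chi_\Omega)|b|^2}\le1/v-1$. For any
$c>0$, it follows that
\[
\av{(1-\chi)\min(|b|^2,c)}\le c\,(v-f)+1/v-1 .
\]
By continuity, this holds for all $v\in[f,1]$. Choosing the $v$ closest
to $c^{-1/2}$ gives Eq.~(\ref{major}) for $G(x)=\min(x,c)$, and
$c\to\infty$ gives it for $G(x)=x$. The general case follows from
\[
G(x)=G(0)+G'(\infty)\,x+\int_0^\infty\min(x,c)\,[-dG'(c)].
\]

We now apply H\"older's inequality to Eq.~(\ref{taub}) and use
$G(x)=x^{(n+1)/(2n)}$ with $n\ge1$. The result is
\begin{equation}
\av{z^{n+1}}\ge\frac{|P|^{n+1}}{L_n^{\,n}},\qquad
L_n=n\left(f^{-1/n}-1\right).
\label{moment}
\end{equation}
No yield condition has been used. Equation (\ref{moment}) is therefore
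a constraint without material parameters on the stress (\ref{hardy}) of
every cavitated inherent structure.

Next, let the glass be incompressible and creep with a strain rate $D$
given by $\sqrt{3/2}\,D=\dot\gamma_0(z/k)^n s/z$. The box is dilated at
the volumetric rate $\theta$, so the velocity, continued through the
voids, is $\theta{\bf r}/3$ plus a periodic $H^1$ field. Force balance
gives $\theta\tau=\av{\sigma:D}=\dot\gamma_0\av{z^{n+1}}/k^n$. With
Eq.~(\ref{moment}), we obtain
\begin{equation}
|P|\le k\,n\left(f^{-1/n}-1\right)
\left(|\theta|/\dot\gamma_0\right)^{1/n}.
\label{creep}
\end{equation}
Equality holds for the assemblage. There, the radial velocity is
$\theta R^3/(3r^2)$, so that $z=k[|\theta|/(\dot\gamma_0v)]^{1/n}$ with
$v=r^3/R^3$, and $|P|=\int_f^1z\,dv/v$. This is the hollow-sphere law of
Ref.~\cite{lps}, so the viscoplastic part of the conjecture
\cite{idiart} holds as well. At given $f$ and tension, no void space
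grows more slowly than the assemblage.

Finally, we return to arrested states with $g=k$ and allow a mean shear
stress. We consider an ensemble of void spaces with fraction $f$ whose
distribution is invariant under the rotations of the cube. A single
void space with cubic symmetry is a special case. Averages now include
the ensemble. We write $S=\av{s}=|S|N$, with $N$ a symmetric traceless
unit tensor. For any real $q$, and with $X=1+q^2|b|^2$,
Eq.~(\ref{taub}) and the concavity of the square root give
\begin{align*}
|S|+q\tau&\le k\av{(1-\chi)\,|N+qb|}\\
&\le k\av{(1-\chi)(\sqrt X+q\,N:b/\sqrt X)}.
\end{align*}
The field $b$ rotates with the void space. Thus
$\av{(1-\chi)b/\sqrt X}$ has cubic symmetry and, being traceless,
vanishes. Using Eq.~(\ref{major}) with $G(x)=\sqrt{1+q^2x}$, we get
\[
\frac{|S|+q\tau}{k}\le\sqrt{1+q^2}-\sqrt{f^2+q^2}+qA(q),
\]
where $A(q)=\arsinh(q/f)-\arsinh q$.

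If $|\tau|<k\ln(1/f)$, we can choose $q$ with $A(q)=\tau/k$, and the
terms $q\tau/k$ and $qA$ cancel. We square the remainder and use
$f\cosh A=\sqrt{(1+q^2)(f^2+q^2)}-q^2$. In terms of the macroscopic von
Mises stress $\Sigma=\frac32|S|$, the result is
\begin{equation}
\left(\frac{\Sigma}{Y}\right)^2+2f\cosh\frac{3P}{2Y}\le1+f^2 .
\label{gurson}
\end{equation}
The case $|\tau|=k\ln(1/f)$ follows by scaling $\sigma$ down and taking
the limit. Equation (\ref{gurson}) is Gurson's criterion \cite{gurson}.
Although derived originally for one hollow sphere, it is thus a rigorous
bound for all such ensembles. It shows that shear lowers the ceiling on
the tension of a porous glass. Away from the hydrostatic axis, we do not
claim that it is attained.

\subsection{Compressing the porous glass}

On compression, the second line of Eq.~(\ref{main}) takes over. For an
incompressible glass with $g=k$, the box volume is proportional to
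$1/(1-f)$. By Eq.~(\ref{log}), the work per unit volume of glass in a
slow cycle from $f_1$ to $f_2$ and back obeys
\begin{equation}
W\le2k\int_{f_1}^{f_2}\frac{\ln(1/f)}{(1-f)^2}\,df .
\label{loop}
\end{equation}
Under the radial flow given above, an assemblage remains an assemblage
and is at yield throughout. It follows $P=-k\ln(1/f)$ on expansion and
$P=k\ln(1/f)$ on compression \cite{carroll}. Its hysteresis loop
therefore encloses that of every other geometry, and Eq.~(\ref{loop}) is
sharp.

We also ask what happens when a linear glass is returned to a density at
which the uniform state has the pressure $P_0\ge0$. From
$\delta=f-P/K=-P_0/K$ and Eq.~(\ref{main}), we find
\begin{equation}
0\le P-P_0=Kf\le K\tilde F(P).
\label{excess}
\end{equation}
Any surviving void raises the pressure, which is the sign observed in
Ref.~\cite{ch}. Since $\tilde F$ is non-increasing, the equation
$P-P_0=K\tilde F(P)$ has a unique root. This root is the largest possible
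final pressure, and every value between $P_0$ and the root belongs to
some arrested state. For the form (\ref{dp}),
$\tilde F=(1+\mu P/k)^{-(1-\mu)/\mu}$ is positive for all $P\ge0$. In
this model, no finite pressure is guaranteed to erase the memory of
cavitation.

\section{Conclusions}

We have determined exactly which combinations of pressure and void
fraction a cavitated glass can sustain, for a broad class of
pressure-dependent yield conditions. The limit is set by hollow spheres,
and no network of voids can exceed it. This closes the gap between the
variational bound (\ref{old}) and the hollow-sphere solution, both for
plastic yielding and for power-law creep.

The phenomena reported in Ref.~\cite{ch} can be understood from this one
result. Negative pressures can persist anywhere within the range
(\ref{main}). At fixed density, the allowed states split into two
families, which makes cavitation abrupt and fixes a minimum jump. The
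finite width of the range turns the binodal into a band and limits both
the hysteresis loop and the final excess pressure.

We close by noting the scope of these statements. The necessity of
Eq.~(\ref{main}) and the moment inequality (\ref{moment}) hold exactly
for particles in force balance. Attainment is proved in the continuum
without surface tension, and the results on densities use
Eq.~(\ref{eos}). In particular, Eq.~(\ref{excess}) assumes that the
cycle leaves the equation of state of the glass unchanged. Our analysis
does not predict the density at which a given sample nucleates its first
cavity, since this depends on local disorder and thermal activation
\cite{guan,kaur}. How closely simulated glasses approach the bounds
remains to be measured, and Eq.~(\ref{moment}) offers a way to do so
without fitting.

\begin{thebibliography}{99}

\bibitem{bouchaud}
E. Bouchaud, D. Boivin, J. L. Pouchou, D. Bonamy, B. Poon, and
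G. Ravichandran, EPL {\bf 83}, 66006 (2008).

\bibitem{murali}
P. Murali, T. F. Guo, Y. W. Zhang, R. Narasimhan, Y. Li, and H. J. Gao,
Phys. Rev. Lett. {\bf 107}, 215501 (2011).

\bibitem{guan}
P. Guan, S. Lu, M. J. B. Spector, P. K. Valavala, and M. L. Falk,
Phys. Rev. Lett. {\bf 110}, 185502 (2013).

\bibitem{sastry}
S. Sastry, Phys. Rev. Lett. {\bf 85}, 590 (2000).

\bibitem{testard}
V. Testard, L. Berthier, and W. Kob,
J. Chem. Phys. {\bf 140}, 164502 (2014).

\bibitem{ch}
P. Chaudhuri and J. Horbach, arXiv:1509.03158 (2015).

\bibitem{altabet}
Y. E. Altabet, F. H. Stillinger, and P. G. Debenedetti,
J. Chem. Phys. {\bf 145}, 211905 (2016).

\bibitem{dattani1}
U. A. Dattani, S. Karmakar, and P. Chaudhuri, arXiv:2109.06902 (2021).

\bibitem{shimada}
M. Shimada and N. Oyama, arXiv:2011.12489 (2020).

\bibitem{dattani2}
U. A. Dattani {\it et al.}, arXiv:2303.04529 (2023).

\bibitem{kaur}
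P. Kaur, N. Ottolenghi, E. Lerner, D. Richard, and E. Bouchbinder,
arXiv:2603.12964 (2026).

\bibitem{hill}
R. Hill, {\it The Mathematical Theory of Plasticity}
(Clarendon Press, Oxford, 1950).

\bibitem{carroll}
M. M. Carroll and A. C. Holt, J. Appl. Phys. {\bf 43}, 1626 (1972).

\bibitem{huang}
Y. Huang, J. W. Hutchinson, and V. Tvergaard,
J. Mech. Phys. Solids {\bf 39}, 223 (1991).

\bibitem{thore}
P. Thor\'e, F. Pastor, J. Pastor, and D. Kondo,
C. R. M\'ecanique {\bf 337}, 260 (2009).

\bibitem{gurson}
A. L. Gurson, J. Eng. Mater. Technol. {\bf 99}, 2 (1977).

\bibitem{lps}
J.-B. Leblond, G. Perrin, and P. Suquet,
Int. J. Plasticity {\bf 10}, 213 (1994).

\bibitem{ponte}
P. Ponte Casta\~neda, J. Mech. Phys. Solids {\bf 39}, 45 (1991).

\bibitem{suquet}
P. Suquet, C. R. Acad. Sci. Paris II {\bf 314}, 1303 (1992).

\bibitem{idiart}
M. I. Idiart, C. R. M\'ecanique {\bf 335}, 363 (2007).

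\bibitem{oss}
Y. Ouyang, D. Spector, and C. B. Stockdale, arXiv:2608.18068 (2026).

\bibitem{burkholder}
D. L. Burkholder, Ann. Probab. {\bf 12}, 647 (1984).

\bibitem{sverak}
V. \v{S}ver\'ak, Arch. Ration. Mech. Anal. {\bf 119}, 293 (1992).

\bibitem{eh}
A. Eremenko and D. H. Hamilton,
Proc. Am. Math. Soc. {\bf 123}, 2793 (1995).

\bibitem{aips}
K. Astala, T. Iwaniec, I. Prause, and E. Saksman,
J. Am. Math. Soc. {\bf 25}, 507 (2012).

\bibitem{guerra}
A. Guerra, arXiv:2608.23388 (2026).

\bibitem{agazzi}
A. Agazzi {\it et al.}, arXiv:2609.28311 (2026).

\bibitem{fz}
D. Faraco and X. Zhong, Arch. Ration. Mech. Anal. {\bf 168}, 245 (2003).

\bibitem{hardy}
R. J. Hardy, J. Chem. Phys. {\bf 76}, 622 (1982).

\bibitem{ks}
D. Kinderlehrer and G. Stampacchia, {\it An Introduction to Variational
Inequalities and Their Applications} (Academic Press, New York, 1980).

\bibitem{cmo}
See S. Conti, S. M\"uller, and M. Ortiz, arXiv:1907.04549 (2019).

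\bibitem{hashin}
Z. Hashin, J. Appl. Mech. {\bf 29}, 143 (1962).

\end{thebibliography}
\end{document}
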